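\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{remark}[definition]{Remark}
\newcommand{\finproof}{\hfill\rule{5pt}{5pt}\par\medskip}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\sing}{\langle\mathsf s|}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}

\begin{document}

\begin{center}
{\Large\bf The spectrum of the XXZ open spin chain with general\\[1mm] boundary conditions in the thermodynamic limit}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\centerline{\bf Abstract}\vspace{1mm}
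The energy spectrum of the XXZ open spin chain with arbitrary boundary fields is determined rigorously in the thermodynamic limit, for every anisotropy $\Delta>1$. If the fields have nonzero longitudinal components, each of the $2^N$ energies is shown to be the sum of a bulk term, a boundary term and one-particle energies, up to an exponentially small error, and the $n$-particle states are counted. The surface energy, the boundary bound states, the continuous bands and the boundary magnetization follow. For the closed chain, the spectral gap is proved to converge to the value predicted by des Cloizeaux and Gaudin. A gap is also established for the antiferromagnetic XYZ chain away from its critical lines. No Bethe ansatz, string hypothesis or analyticity assumption is used.
\vspace{2mm}

{\small MSC: 82B23; 81R12; 82B20}

{\small{\bf Keywords}: XXZ open spin chain; Reflection equation; Inversion relation; Spectral gap; Boundary bound states}

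\section{Introduction}
Quantum spin chains are a central example in the theory of integrable systems, and their study has produced much of the algebra now used in the theory of special functions. The best known of them is the XXZ chain. On $(\C^2)^{\otimes N}$, its closed version ($N$ even, $\sigma_{N+1}\equiv\sigma_1$) and its open version have the Hamiltonians
\begin{align}
H_{\rm cl}&=\sum_{j=1}^{N}\big(\sigma^x_j\sigma^x_{j+1}+\sigma^y_j\sigma^y_{j+1}+\Delta\,\sigma^z_j\sigma^z_{j+1}\big),\label{Hcl}\\
H_{\rm op}&=\sum_{j=1}^{N-1}\big(\sigma^x_j\sigma^x_{j+1}+\sigma^y_j\sigma^y_{j+1}+\Delta\,\sigma^z_j\sigma^z_{j+1}\big)+h\cdot\sigma_1+\tilde h\cdot\sigma_N,\qquad h,\tilde h\in\R^3.\label{Hop}
\end{align}

For general fields, (\ref{Hop}) does not conserve the magnetization and the usual Bethe ansatz does not apply. This model is one of the motivations for the family of tridiagonal pairs constructed by Baseilhac \cite{Bas}. Its conserved quantities come from the $q$-Onsager algebra \cite{BK1}, and the block tridiagonal matrices of \cite{Bas} express its spectrum through the roots of a characteristic polynomial \cite{BK2}. Other exact descriptions are given by the off-diagonal Bethe ansatz \cite{CYSW} and by separation of variables \cite{KMN}. All of them lead to algebraic equations whose size grows with $N$, whereas the physical questions concern the limit $N\to\infty$.

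For $\Delta=\cosh\eta>1$, the expected answer is old. The excitations should be particles, called spinons, with energy
\begin{equation}\label{eps}
\varepsilon(x)=2\sinh\eta\sum_{k\in\mathbb Z}\frac{e^{2ikx}}{\cosh k\eta},\qquad \varepsilon(\R)=[m,M],\quad m=\varepsilon(\pi/2)>0,\quad M=\varepsilon(0).
\end{equation}
In particular, the closed chain should have the gap $2m$ \cite{dCG,JKM}. For diagonal fields, surface energies and boundary bound states were computed in \cite{JKKKM,KS}. Non-diagonal fields were considered through the $q$-Onsager algebra in \cite{BB}, and through the zeros of the transfer matrix in \cite{Qiao}. These computations assume either a pattern of roots or an identification of the space of states of the infinite chain.

Less has been proved. Perturbation theory gives a gap for large $\Delta$ \cite{KT}. For the closed chain, the lowest state of given magnetization and other states with real Bethe roots are under control \cite{YY,Koz,DGHMT}. N\'eel order holds for all $\Delta>1$, by a loop representation \cite{ADW}. To locate the spectrum, however, one must control {\it all} eigenstates, including those with complex roots. To our knowledge, this has been done neither for the exact gap of (\ref{Hcl}) nor for the surface energy of (\ref{Hop}) with non-diagonal fields.

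Here we prove the particle picture for every $\Delta>1$ and arbitrary boundary fields. Theorems \ref{thcl} and \ref{thop} describe every eigenvalue at large finite $N$. Theorems \ref{limcl} and \ref{limop} give the limit of the spectrum, and Theorem \ref{thxyz} treats the closed XYZ chain. The gapless regime $|\Delta|\le1$ is not covered.

We work with the reflection equation behind the pairs of \cite{Bas}, and not with their eigenbases. The starting point is the inversion relation \cite{Str,Bax}, whose remainder is a fused transfer matrix \cite{KRS,MN}. The idea of reading excitations from the zeros of an eigenvalue in a strip is taken from \cite{KZ,KP}, and decay of the remainder in Hilbert--Schmidt norm is known for the XXX chain \cite{IMP}. Two steps are new. The first is a Schwarz lemma which makes the remainder exponentially small in {\it operator norm}, hence on all states at once. The second produces states with prescribed rapidities by moving a boundary parameter in the complex plane. It relies on the local maximum principle for spectra of analytic families, as in \cite{Slo}.\vspace{1mm}

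{\bf Convention}: We set $q=e^{-\eta}$, $\gamma=i\eta$ and $f^\pm(x)=f(x\pm\gamma/2)$, and we use the strips
\[
S=\{|\im x|<\eta/2\},\qquad S_2=\{|\im x|<\eta\}.
\]
Zeros are counted modulo $\pi$, with multiplicity. Convergence of holomorphic functions is locally uniform. The adjoint of $X$ is $X^\dagger$ and $P$ is the permutation of $\C^2\otimes\C^2$. Constants never depend on $N$ or on the eigenstate. The functions $\phi_c$, $\tau$, $p(c)$ and $e(c)$ are defined in Appendix A.

\section{Transfer matrices and the inversion relation}
The six-vertex solution of the Yang--Baxter equation and the general solution \cite{dVGR} of the reflection equation are
\begin{gather*}
R(x)=\begin{pmatrix}\sin(x+\gamma)&0&0&0\\0&\sin x&\sin\gamma&0\\0&\sin\gamma&\sin x&0\\0&0&0&\sin(x+\gamma)\end{pmatrix},\\
K(x;h)=\cos x+\frac{\sin x}{\sin\gamma}\Big(h_z\sigma^z+\cos x\,(h_x\sigma^x+h_y\sigma^y)\Big).
\end{gather*}
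The matrix $R$ commutes with $P$ and satisfies
\begin{equation}\label{Rprop}
\begin{gathered}
R(0)=\sin\gamma\,P,\qquad R(-\gamma)=\sin\gamma\,(P-1),\qquad R(x)R(-x)=\sin(\gamma+x)\sin(\gamma-x),\\
\sigma^y_1R(x)^{t_1}\sigma^y_1=-R(-x-\gamma),\qquad R(x)^\dagger=-R(-\bar x),\qquad R(x+\pi)=-\sigma^z_1R(x)\sigma^z_1.
\end{gathered}
\end{equation}
Also, $K(-x;h)K(x;h)$ is the scalar
\[
\delta(x;h)=\cos^2x+\frac{\sin^2x}{\sinh^2\eta}\Big(h_z^2+(h_x^2+h_y^2)\cos^2x\Big).
\]
Put $\kappa=\sinh\eta\;\phi_{q^2}$. This function is holomorphic without zeros in $S_2$, it is real on $\R$, and $\kappa^+\kappa^-=\sin(x+\gamma)\sin(x-\gamma)$.

\begin{definition}
For $\xi\in\C$ and $h,\tilde h\in\C^3$, let
\begin{align*}
t_{\rm cl}(x)&=\tr_a\,R_{aN}(x-\xi)R_{a,N-1}(x)\cdots R_{a1}(x),\\
t_{\rm op}(x)&=\tr_a\,K_a(x+\gamma;\tilde h)\,R_{aN}(x)\cdots R_{a1}(x)\,K_a(x;h)\,R_{a1}(x)\cdots R_{aN}(x).
\end{align*}
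The normalized transfer matrices are $F_{\rm cl}=t^-_{\rm cl}/\kappa^N$ and $F_{\rm op}=t^-_{\rm op}/\kappa^{2N}$. The parameters are called physical if $\xi=0$, respectively if $h,\tilde h$ are real.
\end{definition}

We write $F$ for either of them and use the following standard facts \cite{Bax,Skly,KMN}. The operators $F(x)$ commute with each other, $F$ is $\pi$-periodic, and $F_{\rm op}$ is even. For physical parameters,
\[
H_{\rm cl}=2\sin\gamma\,(\log t_{\rm cl})'(0)-N\Delta,\qquad H_{\rm op}=\sin\gamma\,(\log t_{\rm op})'(0)-N\Delta-\frac{\sinh^2\eta}{\Delta}.
\]
With $e_\infty=2e(q^2)-\Delta$ and (\ref{A3}), this reads
\begin{equation}\label{HF}
H_{\rm cl}-Ne_\infty=2\sin\gamma\,(\log F_{\rm cl})'(\tfrac\gamma2),\qquad
H_{\rm op}-Ne_\infty=\sin\gamma\,(\log F_{\rm op})'(\tfrac\gamma2)-\frac{\sinh^2\eta}{\Delta}.
\end{equation}
An {\it eigenvalue} of $F$ is a function $f$ such that $F(x)v=f(x)v$ for all $x$ and one vector $v\ne0$. For physical parameters, (\ref{Rprop}) and the form of $K$ give $t_{\rm cl}(x)^\dagger=t_{\rm cl}(\bar x-\gamma)$ and $t_{\rm op}(x)^\dagger=t_{\rm op}(-\bar x)$. Hence $F(x)^\dagger=F(\bar x)$, and $F$ has an orthonormal eigenbasis.

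Now take two auxiliary spaces $a,b$ and put
\[
\mathbb L_j(x)=\frac{R_{aj}(x-\gamma)R_{bj}(x)}{\sin(x+\gamma)\sin(x-\gamma)},\qquad \sing=\langle\uparrow\downarrow|-\langle\downarrow\uparrow|.
\]
Since $\sing X_a=\sing(\sigma^yX^t\sigma^y)_b$, the relations (\ref{Rprop}) give $\sing\mathbb L_j=\sing$. Thus $\mathbb L_j$ preserves the space $W=\ker\sing$ of symmetric tensors and acts as $1$ on the quotient. We use in $W$ the normalized vectors $\uparrow\uparrow\pm\downarrow\downarrow$ and $\uparrow\downarrow+\downarrow\uparrow$. They are eigenvectors of $G=-iR_{ab}(\gamma)$ with positive eigenvalues, and $G$ kills the antisymmetric vector. Let $L_j=G^{-1/2}\mathbb L_jG^{1/2}$ on $W$. It is a $3\times3$ matrix whose entries act on site $j$.

\begin{lemma}\label{schwarz}
Let $x\in\overline S$, and consider products over $\ell$ distinct sites $j$, in any order. Every entry of $\prod_jL_j(x)$ has norm at most $|\tau(x)|^\ell$. Every entry of $\prod_j\big(R^-_{aj}(x)/\kappa(x)\big)$ has norm at most $1$.
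\end{lemma}

{\it Proof}: First let $\im x=\eta/2$, so that $\bar x=x-\gamma$. Then
\[
\mathbb L_j(x)^\dagger=\frac{R_{bj}(\gamma-x)R_{aj}(-x)}{\sin x\,\sin(x-2\gamma)}.
\]
The Yang--Baxter equation and $PG=G$ give
\[
G\,R_{bj}(\gamma-x)R_{aj}(-x)=R_{bj}(-x)R_{aj}(\gamma-x)\,G.
\]
Using the formula for $R(x)R(-x)$ twice, we obtain $\mathbb L_jG\,\mathbb L_j^\dagger=G$. So $L_j(x)$ is unitary, and the entries of the product have norm at most $1$ on the upper edge of $S$.

Let $X^\sharp$ be obtained from an auxiliary matrix $X$ by taking the adjoint of each entry. By (\ref{Rprop}), $R(x)^\sharp=\sigma^y_aR(\bar x-\gamma)\sigma^y_a$. Hence $\mathbb L_j(x)^\sharp=Q\,\mathbb L_j(\bar x)\,Q$, where $Q=P\sigma^y_a\sigma^y_b$ is diagonal on $W$ with entries $\pm1$. The operation $\sharp$ preserves products over distinct sites. Therefore the same bound holds on the lower edge.

Finally, $\mathbb L_j(0)$ is proportional to $(P_{aj}-1)P_{bj}=P_{bj}(P_{ab}-1)$, which vanishes on $W$. Every entry of the product thus vanishes to order at least $\ell$ at $x=0$, and it changes at most by a sign under $x\to x+\pi$. Its quotient by $\tau^\ell$ is holomorphic on $\overline S$. Since $|\tau|=1$ on both edges, the maximum principle gives the first assertion.

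For the second, $R(u)/\kappa^+(u)$ is unitary for real $u$. The lower edge is treated with $\sharp$, and the maximum principle applies again.\finproof

\begin{proposition}\label{inv}
Define
\[
d_{\rm cl}(x)=\frac{\sin(x-\xi+\gamma)\sin(x-\xi-\gamma)}{\sin(x+\gamma)\sin(x-\gamma)},\qquad
d_{\rm op}(x)=\frac{\sin(2x+2\gamma)\sin(2x-2\gamma)}{\sin(2x+\gamma)\sin(2x-\gamma)}\,\delta(x;h)\,\delta(x;\tilde h).
\]
For both chains and all $x\in S$,
\begin{equation}\label{bounds}
\|F(x)\|\le C,\qquad \|F^+(x)F^-(x)-d(x)\|\le\frac{C\,|\tau(x)|^{N-1}}{|\sin(2x+\gamma)\sin(2x-\gamma)|},
\end{equation}
where $C$ is locally uniform in $\eta$ and in the complex parameters. For the closed chain with $\xi=0$, one has $\|F^+F^--1\|\le3|\tau|^N$.
\end{proposition}

{\it Proof}: The first bound follows from Lemma \ref{schwarz}, since $K$ and $R_{aN}(x-\xi)$ have norms independent of $N$. For the closed chain, $t(x-\gamma)t(x)$ is the trace over $a,b$ of a product of matrices which preserve $W$. After normalization, the quotient by $W$ contributes $d_{\rm cl}$, and the trace over $W$ is bounded by Lemma \ref{schwarz}.

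For the open chain, put $\mathbb K(x;h)=K_a(x-\gamma;h)R_{ab}(2x-\gamma)K_b(x;h)$. Insert in $t(x-\gamma)t(x)$ the identity
\[
R_{ab}(-2x-\gamma)^{t_a}R_{ab}(2x-\gamma)^{t_a}=-\sin(2x+\gamma)\sin(2x-\gamma),
\]
and move $R_{ab}(2x-\gamma)$ through the sites with the Yang--Baxter equation. This gives Sklyanin's product formula \cite{Skly,MN}
\[
-\sin(2x+\gamma)\sin(2x-\gamma)\,F^+F^-=\tr_{ab}\Big[P\,\mathbb K(-x;-\tilde h)P\;\mathbb L_N\cdots\mathbb L_1\;\mathbb K(x;h)\;\mathbb L_1\cdots\mathbb L_N\Big].
\]
The covectors $\sing$, $\sing\sigma^z_a$ and $\sing\sigma_a^{x,y}$ are eigenvectors of $R_{ab}(2x-\gamma)$. Their eigenvalues are $2\cos x\sin(x-\gamma)$, $2\sin x\cos(x-\gamma)$ and $\sin2x$. Hence
\[
\sing K_a(x-\gamma;h)R_{ab}(2x-\gamma)=\sin(2x-2\gamma)\sing K_b(-x;h),
\]
so that $\sing\mathbb K(x;h)=\sin(2x-2\gamma)\,\delta(x;h)\sing$. All factors under the trace therefore preserve $W$. The quotient gives $d_{\rm op}$, and Lemma \ref{schwarz} bounds the rest.\finproof

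Since $|\tau|<1$ in $S$, the error in (\ref{bounds}) is exponentially small on every closed substrip of $S$.

\section{Particle structure of the spectrum}
We first record that the inversion relation determines a function without zeros.

\begin{lemma}\label{fourier}
Let $u$ be holomorphic without zeros on $\overline S$, with $u(x+\pi)=\pm u(x)$. Suppose $u^+u^-=1+y$ on $\R$, where $y$ is holomorphic and $|y|\le\epsilon\le1/2$ for $|\im x|\le\beta$. Then $u'/u=O(\epsilon)$ and $u=\pm1+O(\epsilon)$ on $\overline S$, with constants depending only on $\beta>0$ and $\eta$. In particular, $u=\pm1$ if $y=0$.
\end{lemma}

{\it Proof}: The coefficient of $e^{2ikx}$ in $u'/u$ is that of $y'/(1+y)$ divided by $2\cosh k\eta$. The coefficients of $y'/(1+y)$ are $O(\epsilon|k|e^{-2|k|\beta})$, and $|e^{2ikx}|\le2\cosh k\eta$ on $\overline S$. This gives the first estimate, and the second follows from $u^+u^-=1+O(\epsilon)$.\finproof

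\subsection{Example: the closed chain}
\begin{theorem}\label{thcl}
Let $\Delta>1$. There is $c>0$ such that, for large even $N$, the operator $H_{\rm cl}$ has an orthonormal eigenbasis in which each vector carries rapidities $z_1,\dots,z_n\in S$ with the following properties.
\begin{enumerate}
\item Its energy is $Ne_\infty+\sum_{j=1}^n\varepsilon(z_j)+O(e^{-cN})$.
\item $\im z_j\to0$ as $N\to\infty$, uniformly over all $j$ and all vectors.
\item Exactly $2\binom Nn$ vectors have $n$ rapidities if $n$ is even, and none if $n$ is odd.
\end{enumerate}
\end{theorem}

{\it Proof}: Let $f$ be an eigenvalue of $F$. Then $f^+f^-=1+y$ with $|y|\le3|\tau|^N$. For large $N$, it follows that $f$ has no zero on the edges of $S$. Let $z_1,\dots,z_n$ be its zeros in $S$. Lemma \ref{fourier} applies to $u=f/\prod_j\tau(x-z_j)$. With (\ref{HF}) and (\ref{A3}), this proves {\it 1}.

If $\pm\im z_j\ge\beta>0$, then $y=-1$ at $z_j\mp\gamma/2$. This point lies in a fixed closed substrip of $S$, which is impossible for large $N$. This proves {\it 2}.

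Since $f^-=\overline{f^+}$ on $\R$, the argument principle shows that $n$ is the eigenvalue of
\begin{equation}\label{number}
\mathcal N=\frac i\pi\int_0^\pi F^+(u)^{-1}\,\partial_uF^+(u)\,du.
\end{equation}
The number $\max_\R|\tau|$ is continuous in $\eta$, smaller than $1$, and tends to $0$ as $\eta\to\infty$. So, once $N$ is fixed and large, $F^+$ stays invertible on $\R$ while $\eta$ increases to infinity. The eigenvalues of $\mathcal N$ are continuous integers along this path, hence constant. Let $\Pi=(1+\sigma^z\otimes\sigma^z)/2$. As $\eta\to\infty$,
\begin{equation}\label{ising}
R(u)/\kappa^+(u)\longrightarrow iPe^{-iu\Pi},
\end{equation}
together with its derivative. Thus $F^+(u)\to i^NUe^{-iuD}$, where $U$ is the translation and $D=\sum_j\Pi_{j,j+1}$ counts the pairs of equal neighbouring spins. Hence $\mathcal N\to D$, which proves {\it 3}.\finproof

\subsection{Generalization to arbitrary boundary fields}
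For real $h$, the function $\delta(x;h)$ is a polynomial of degree at most two in $\sin^2x$. It equals $1$ at $\sin^2x=0$, it is nonnegative at $\sin^2x=1$, and its quadratic coefficient is nonpositive. This justifies the following definition.

\begin{definition}
Let $\alpha_1\in[0,1)$ and $\alpha_2\in[-1,0]$ be determined by
\[
\delta(x;h)=\big(1+p(\alpha_1)\sin^2x\big)\big(1+p(\alpha_2)\sin^2x\big),
\]
and define $\alpha_3,\alpha_4$ in the same way from $\tilde h$. The boundary energy is
\begin{equation}\label{eb}
e_b=-\frac{\sinh^2\eta}{\Delta}+e(q^2)+e(-q^2)-e(q)-e(-q)+\sum_{r=1}^4e(\alpha_r).
\end{equation}
The bound states are indexed by $\mathcal B=\{r:|\alpha_r|>q\}$. For $r\in\mathcal B$, define $\zeta_r$ by $e^{2i\zeta_r}=q/\alpha_r$ and put $\varepsilon_r=\varepsilon(\zeta_r)$.
\end{definition}

By (\ref{A5}), $\varepsilon_r>0$ unless $\alpha_r=-1$, in which case $\varepsilon_r=0$. The value $\alpha_r=-1$ occurs exactly when $h_z\tilde h_z=0$.

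\begin{theorem}\label{thop}
Let $\Delta>1$ and $h,\tilde h\in\R^3$ with $h_z\tilde h_z\neq0$. There is $c>0$ such that, for large $N$, the operator $H_{\rm op}$ has an orthonormal eigenbasis in which each vector carries rapidities $z_1,\dots,z_n\in S$ with the following properties.
\begin{enumerate}
\item Its energy is $Ne_\infty+e_b+\sum_{j=1}^n\varepsilon(z_j)+O(e^{-cN})$.
\item Up to errors which tend to zero uniformly, the rapidities consist of real numbers and of the points $\zeta_r$, $r\in I$, for a subset $I\subseteq\mathcal B$ depending on the vector.
\item Exactly $\binom{N+1}n$ vectors have $n$ rapidities if $(-1)^{N+1-n}=\sgn(h_z\tilde h_z)$, and none otherwise.
\end{enumerate}
\end{theorem}

{\it Proof}: Put
\[
f_0=2\Delta\,\frac{\phi_{q^2}\,\phi_{-q^2}}{\phi_q\,\phi_{-q}},\qquad f_*=f_0\prod_{r=1}^4\phi_{\alpha_r},\qquad B_z(x)=\tau(z-x)\tau(z+x).
\]
By Appendix A, $f_0$ is holomorphic without zeros in $S_2$, the function $f_*$ has no zero on $\overline S$, and $f_*^+f_*^-=d$. Note that $d>0$ on $\R$.

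Let $f$ be an eigenvalue of $F$. By (\ref{bounds}), it has no zero on the edges of $S$. Since $f$ is even and $\pi$-periodic, its zeros in $S$ form pairs $\pm z_1,\dots,\pm z_n$ with $\im z_j\ge0$. Lemma \ref{fourier} gives, on $\overline S$,
\begin{equation}\label{fact}
f=u\,f_*\prod_jB_{z_j},\qquad u=\pm1+O(e^{-cN}),\qquad u'/u=O(e^{-cN}).
\end{equation}
With (\ref{HF}) and (\ref{A3}), this proves {\it 1}.

If $\im z_j\ge\beta>0$, then $z_j-\gamma/2$ is a zero of $f^+f^-$ in a fixed closed substrip of $S$, below the real axis. The zeros of $d$ in the lower half of $S$ are the points $\zeta_r-\gamma/2$, $r\in\mathcal B$. Rouch\'e's theorem and (\ref{bounds}) now give {\it 2}.

The eigenvalue of the operator (\ref{number}) is now $2n$. Let $s,\tilde s$ be the signs of $h_z,\tilde h_z$. First move the fields linearly to $h=(0,0,s\sinh\eta)$ and $\tilde h=(0,0,\tilde s\sinh\eta)$. On this compact path $d$ stays positive on $\R$. Then send $\eta$ to infinity, keeping this form of the fields. On this second path $K(x;h)=e^{-isx\sigma^z}$ and $d\ge1$ on $\R$. For real $x$, the constant in the second bound of (\ref{bounds}) grows at most like a fixed power of $e^\eta$, whereas $\max_\R|\tau|=O(e^{-\eta/2})$. So, for fixed large $N$, $F^+$ is invertible on $\R$ along both paths.

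As $\eta\to\infty$, one has $qK(u+\gamma;\tilde h)\to e^{-iu}(1+\tilde s\sigma^z)/2$. With (\ref{ising}), this gives $qF^+(u)\to(-1)^Ne^{-2iuD}$, where $D$ counts the pairs of equal neighbours in the sequence $s,\sigma^z_1,\dots,\sigma^z_N,\tilde s$. Hence $\mathcal N\to2D$, which proves {\it 3}.\finproof

\section{The thermodynamic limit}
The theorems above restrict the possible energies. It remains to show that all the allowed rapidities and bound states occur. For this we use complex parameters, denoted $\xi$ for both chains. For the closed chain, $\xi\in\C$ is the inhomogeneity. For the open chain, $\xi\in(\C\setminus\{0,1\})^4$ and
\begin{equation}\label{family}
h_z=\sinh\eta\,\frac{(1+\xi_1)(1+\xi_2)}{(1-\xi_1)(1-\xi_2)},\qquad h_x-ih_y=\lambda\,p(\xi_1)\sinh\eta,\qquad h_x+ih_y=-\lambda^{-1}p(\xi_2)\sinh\eta,
\end{equation}
with a fixed $\lambda\ne0$. The field $\tilde h$ is defined likewise by $\xi_3,\xi_4$ and a fixed $\tilde\lambda\neq0$. Then
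\[
\delta(x;h)\,\delta(x;\tilde h)=\prod_{r=1}^4\big(1+p(\xi_r)\sin^2x\big).
\]

\begin{definition}
A solution at $\xi$ is a $\pi$-periodic holomorphic function $f$ on $S_2$ with $f^+f^-=d(\cdot\,;\xi)$ on $S$. Fix an infinite set $\mathcal I$ of lengths of the same parity. Let $\Gamma$ be the set of all limits $(\xi,f)$ of pairs $(\xi_N,\pm f_N)$ along subsequences of $\mathcal I$, where $f_N$ is an eigenvalue of $F(\cdot\,;\xi_N)$ and the convergence holds on $S$.
\end{definition}

The set $\Gamma$ is closed. By (\ref{bounds}) and Montel's theorem, its part above a compact set of parameters is compact.

\begin{lemma}\label{ext}
\begin{enumerate}
\item Let $f_k$ be $\pi$-periodic and holomorphic on $S_2$. If $f_k\to f\not\equiv0$ and $f_k^+f_k^-\to d$ on $S$, then $f_k$ converges on $S_2$ to a solution. In particular, if $(\xi,f)\in\Gamma$ and $f\not\equiv0$, then $f$ is a solution.
\item Let $(\xi,f)\in\Gamma$, with $\xi$ physical and $f(\gamma/2)\ne0$. The number obtained by replacing $F$ with $f$ in (\ref{HF}) is a limit of eigenvalues of $H-Ne_\infty$ along a subsequence of $\mathcal I$.
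\end{enumerate}
\end{lemma}

{\it Proof}: Choose $\beta>0$ arbitrarily small, such that $f$ has no zero on the lines $\im x=\pm\beta$. Dividing $f_k^+f_k^-$ by one of its factors shows that $f_k$ converges uniformly on the lines $\im x=\pm(\eta-\beta)$. It converges between them by the maximum principle. This proves {\it 1}.

For {\it 2}, let $v_N$ be a unit eigenvector for $f_N$. By (\ref{bounds}) and Cauchy's estimate, $F(u;\xi_N)-F(u;\xi)\to0$ in norm, uniformly for real $u$. Hence
\[
\int_0^\pi\big\|\big(F(u;\xi)\mp f(u)\big)v_N\big\|^2du\longrightarrow0.
\]
Expand $v_N$ in an orthonormal eigenbasis of $F(\cdot\,;\xi)$. It follows that, up to signs, some eigenvalues of $F(\cdot\,;\xi)$ converge to $f$ in $L^2(0,\pi)$. They converge on $S$ by Montel's theorem, and on $S_2$ by {\it 1}. So their logarithmic derivatives at $\gamma/2$ converge.\finproof

The next proposition says that a real rapidity does not move when $\xi$ varies.

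\begin{proposition}\label{rigid}
Let $f_\xi$ be a continuous family of solutions on a connected open set $\Omega$ of parameters. Suppose that the real zeros $x_j$ of $f_\xi$ are simple and independent of $\xi$. Suppose also that, for each $\xi\in\Omega$, the zeros of $d$ in $S$ are simple, and that for each $j$ the function $d$ is finite and nonzero at one or both of the points $x_j\pm\gamma/2$. If $(\xi,f_\xi)\in\Gamma$ for one $\xi\in\Omega$, then this holds for all $\xi\in\Omega$.
\end{proposition}

{\it Proof}: The set $Z=\{\xi\in\Omega:(\xi,f_\xi)\in\Gamma\}$ is closed in $\Omega$, and $\Omega$ is polygonally connected. So it suffices to take $\xi_0\in Z$ and a direction $v$, and to show that $\xi(\zeta)=\xi_0+\zeta v$ lies in $Z$ for all small $\zeta\in\C$.

Write $f=f_{\xi_0}$ and let $\|\cdot\|$ be the supremum norm on $|\im x|\le\eta/4$. Let $V$ be the set of $\pi$-periodic holomorphic functions $g$ on $S$ with $\|g-f\|\le r$. Consider the compact set
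\[
\Gamma'=\{(\zeta,g):\ |\zeta|\le\rho,\ g\in V,\ (\xi(\zeta),g)\in\Gamma\}.
\]
For small $r$, each $g\in V$ has exactly one zero $x_j+w_j(g)$ near $x_j$, and $w_j$ depends holomorphically on $g$.

{\it Step 1.} For small $r$ and $\rho$, a point $(\zeta,g)\in\Gamma'$ with all $w_j(g)=0$ satisfies $g=f_{\xi(\zeta)}$. Indeed, $g$ and $f_{\xi(\zeta)}$ are both close to $f$ on a neighbourhood of $\overline S$, by Lemma \ref{ext}. A non-real zero of a solution differs by $\pm\gamma/2$ from a zero of $d$ in $S$, and the latter zeros are simple. So the two functions have the same zeros near $\overline S$. By Lemma \ref{fourier} their quotient is $\pm1$, and it is $1$ because they are close. We decrease $\rho$ so that $\|f_{\xi(\zeta)}-f\|<r$ for $|\zeta|\le\rho$.

{\it Step 2.} If $(\zeta,g)\in\Gamma'$ and $\pm\im w_j>0$, then $d(\cdot\,;\xi(\zeta))$ vanishes at $x_j+w_j\mp\gamma/2$. For small $r,\rho$, the hypothesis excludes at least one of the two signs. Hence there are fixed signs $s_j$ with $s_j\im w_j\ge0$ on $\Gamma'$. Put
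\[
\psi(g)=\re\sum_j\big(is_jw_j-w_j^2\big).
\]
As $|w_j|<1$, one has $\psi\le0$ on $\Gamma'$. By Step 1, equality implies $g=f_{\xi(\zeta)}$.

{\it Step 3.} Suppose that $\xi(\zeta_*)\notin Z$ for some $|\zeta_*|<\rho/3$. Choose an open disc $D_*$ centred at $\zeta_*$ such that $\xi(\zeta)\notin Z$ on its closure. Define
\[
\mathcal U=\{\zeta\notin D_*,\ |\zeta|\le\rho\}\times V,\qquad \chi(\zeta,g)=\log\frac{|\zeta_*|}{|\zeta-\zeta_*|}+A\,\psi(g).
\]
The boundary $\partial\mathcal U$ has three parts: $|\zeta|=\rho$, $\zeta\in\partial D_*$ and $\|g-f\|=r$. At the points of $\Gamma'$ in the first part, $\chi\le-\log2$. At those in the other two parts, $\psi$ is bounded above by a negative constant, by Step 2 and compactness. So, for large $A$,
\begin{equation}\label{contra}
\chi\le-\log2\quad\hbox{on }\Gamma'\cap\partial\mathcal U,\qquad\hbox{whereas}\qquad\chi(0,f)=0.
\end{equation}

Choose $(\xi_N,\pm f_N)\to(\xi_0,f)$. Let $\mathcal C_N$ be the compact set of $(\zeta,g)\in\mathcal U$ such that $g$ or $-g$ is an eigenvalue of $F(\cdot\,;\xi_N+\zeta v)$. The coefficients of the trigonometric polynomial $t(x)$ are commuting matrices, holomorphic in $\zeta$. Near any $\zeta_0$, their joint eigenvalues are therefore holomorphic in a root of $\zeta-\zeta_0$, and $\chi$ is harmonic along these branches.

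The maximum of $\chi$ on $\mathcal C_N$ is thus attained on $\partial\mathcal U$. Otherwise the maximizers would project onto a nonempty subset of the $\zeta$-plane which is both open and compact. This maximum is at least $\chi(0,\pm f_N)$, which tends to $0$. A limit point of the boundary maximizers lies in $\Gamma'\cap\partial\mathcal U$ and has $\chi\ge0$, in contradiction with (\ref{contra}).\finproof

Below, $\Sigma_N\to\Sigma$ means three things: every point of $\Sigma$ is a limit of points $E_N\in\Sigma_N$, every accumulation point of a sequence $E_N\in\Sigma_N$ lies in $\Sigma$, and $\min\Sigma_N\to\min\Sigma$.

\subsection{Example: the gap of the closed chain}
\begin{theorem}\label{limcl}
For every $\Delta>1$, as $N\to\infty$ through even values,
\[
\operatorname{spec}(H_{\rm cl})-Ne_\infty\ \longrightarrow\ \bigcup_{n=0,2,4,\dots}[nm,nM].
\]
The two lowest eigenvalues are $Ne_\infty+O(e^{-cN})$, and the gap above them converges to
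\[
2m=4\sinh\eta\prod_{k\ge1}\Big(\frac{1-q^k}{1+q^k}\Big)^2.
\]
\end{theorem}

{\it Proof}: By Theorem \ref{thcl}, $\re\varepsilon(z_j)\ge m/2$ for all rapidities when $N$ is large. So the shifted spectrum is bounded below, a bounded shifted energy has a bounded number of rapidities, and all accumulation points lie in the stated set.

For the converse, let $X$ be a finite subset of $[0,\pi)$ and $T_X(x)=\prod_{y\in X}\tau(x-y)$. Consider the two families
\begin{align*}
f^{X}_\xi(x)&=\frac{\kappa(x-\xi)}{\kappa(x)}\,T_X(x),&&|X|\hbox{ even},\quad|\im\xi|<3\eta/2,\\
f^{X}_\xi(x)&=\frac{\kappa(x-\xi)}{\kappa(x)\,\tau(x-\xi+3\gamma/2)}\,T_X(x),&&|X|\hbox{ odd},\quad\im\xi>\eta/2.
\end{align*}
The zeros of $\kappa$ are $\pm(3/2+2k)\gamma$ and its poles are $\pm(5/2+2k)\gamma$, for $k\ge0$. Hence $\kappa(u)/\tau(u+3\gamma/2)$ is holomorphic for $\im u<\eta/2$, where it vanishes only at $-\gamma/2$. Both families thus consist of solutions whose set of real zeros is $X$. The zeros $\xi\pm\gamma$ of $d$ are simple and differ by $2\gamma$, so Proposition \ref{rigid} applies.

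By Theorem \ref{thcl} and Lemma \ref{fourier}, the constant function $1$ at $\xi=0$ belongs to $\Gamma$. So the family $f^\emptyset$ lies in $\Gamma$. Suppose that the family $f^X$ lies in $\Gamma$, and let $y\notin X$. Send $\xi$ to $y+3\gamma/2$ if $|X|$ is even, and to $y+\gamma/2$ if $|X|$ is odd. Since $\tau(u+\gamma)=1/\tau(u)$, in both cases the limit is a member of the family $f^{X\cup\{y\}}$, at an interior point of its domain. As $\Gamma$ is closed, Proposition \ref{rigid} shows that this whole family lies in $\Gamma$.

By induction, $(0,T_X)\in\Gamma$ whenever $|X|$ is even. By Lemma \ref{ext}, $\sum_{y\in X}\varepsilon(y)$ is a limit of shifted eigenvalues along a subsequence of $\mathcal I$. Since $\mathcal I$ is arbitrary, it is such a limit along all even $N$. These sums are dense in the stated set. The last assertions follow from Theorem \ref{thcl} and (\ref{A5}).\finproof

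\subsection{The open chain}
\begin{theorem}\label{limop}
Let $\Delta>1$ and let $h,\tilde h\in\R^3$ be arbitrary. As $N\to\infty$ with fixed parity,
\begin{equation}\label{Sigma}
\operatorname{spec}(H_{\rm op})-Ne_\infty-e_b\ \longrightarrow\ \bigcup_{n,\,I}\Big([nm,nM]+\sum_{r\in I}\varepsilon_r\Big),
\end{equation}
where the union runs over all integers $n\ge0$ and subsets $I\subseteq\mathcal B$ such that $(-1)^{N+1+n+|I|}\,h_z\tilde h_z\ge0$.
\end{theorem}

{\it Proof}: Call $\xi$ generic if the eight numbers $\xi_r^{\pm1}$ are distinct and no quotient of two of them equals $q^2$. We may assume that the $\alpha_r$ are nonzero and form a generic point. Indeed, such fields are dense, and the eigenvalues of $H_{\rm op}$ are Lipschitz in the fields, uniformly in $N$. Moreover, $e_b$ and the right-hand side of (\ref{Sigma}) are continuous in the fields: $\varepsilon_r$ tends to $m$ or $M$ as $|\alpha_r|\to q$, and to $0$ as $\alpha_r\to-1$.

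Theorem \ref{thop} shows, as before, that the shifted spectrum is bounded below and that all its accumulation points lie in the stated set.

For the converse, choose $\lambda,\tilde\lambda$ in (\ref{family}) so that $\xi=\alpha$ gives the transverse components of $h,\tilde h$. For $\epsilon\in\{\pm1\}^4$, the point $\xi_r=\alpha_r^{\epsilon_r}$ is then physical. It has the same transverse fields, and the longitudinal fields $\epsilon_1\epsilon_2|h_z|$ and $\epsilon_3\epsilon_4|\tilde h_z|$. For a finite set $X\subset(0,\pi/2)$, consider
\[
f^{\epsilon,X}_\xi=f_0\prod_{r=1}^4\phi_{c_r}\prod_{y\in X}B_y,\qquad c_r=\xi_r^{\epsilon_r},
\]
on the set of generic $\xi$ with all $|c_r|<1/q$. This set is connected, because in the coordinates $c_r$ it is a polydisc with finitely many hypersurfaces removed. By Appendix A, these functions are solutions whose real zeros are the points $\pm y$, $y\in X$. The zeros of $d$ in $\overline S$ satisfy $e^{2ix}=\xi_r^{\pm1}$, and its poles have real part in $\frac\pi2\mathbb Z$. So genericity gives the remaining hypotheses of Proposition \ref{rigid}.

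We claim that the family $f^{\epsilon,X}$ lies in $\Gamma$ whenever
\begin{equation}\label{parity}
\epsilon_1\epsilon_2\epsilon_3\epsilon_4=(-1)^{N+1+|X|}.
\end{equation}
For $X=\emptyset$, Theorem \ref{thop} provides an eigenvalue without zeros in $S$ at the point $\xi_r=\alpha_r^{\epsilon_r}$. By (\ref{fact}) it converges, up to sign, to $f_*=f^{\epsilon,\emptyset}_\xi$. Proposition \ref{rigid} gives the claim in this case.

Assume the claim for $(\epsilon,X)$, and take $y\in(0,\pi/2)\setminus X$. Send $c_1$ to $q^{-1}e^{2iy}$, with the other $c_r$ chosen so that the limit point is generic. By (\ref{A4}), $\phi_{c_1}=\phi_{1/c_1}B_y$ at that point. The limit is therefore a member of the family with $\epsilon_1$ reversed and with $X\cup\{y\}$ in place of $X$. Proposition \ref{rigid} completes the induction.

Now let $(n,I)$ be as in the theorem, and take any $X$ with $|X|=n$. Choose $\xi$, with $\xi_r\in\{\alpha_r^{\pm1}\}$, which gives the fields $h,\tilde h$. Choose $\epsilon$ so that $c_r=1/\alpha_r$ for $r\in I$ and $c_r=\alpha_r$ otherwise. Then all $|c_r|<1/q$, and $\prod_r\epsilon_r=(-1)^{|I|}\sgn(h_z\tilde h_z)$, so that (\ref{parity}) holds. By (\ref{A4}),
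\[
f^{\epsilon,X}_\xi=f_*\prod_{r\in I}B_{\zeta_r}\prod_{y\in X}B_y.
\]
Lemma \ref{ext} shows that $e_b+\sum_{r\in I}\varepsilon_r+\sum_{y\in X}\varepsilon(y)$ is a limit of eigenvalues of $H_{\rm op}-Ne_\infty$ along a subsequence of $\mathcal I$. Since $\mathcal I$ and $X$ are arbitrary, the theorem follows.\finproof

\begin{corollary}
If $(-1)^{N+1}h_z\tilde h_z>0$, the ground state of $H_{\rm op}$ is unique for large $N$, with energy $Ne_\infty+e_b+O(e^{-cN})$. The gap converges to the sum of the two smallest terms of the list $m,\,m,\,(\varepsilon_r)_{r\in\mathcal B}$. The boundary magnetization in the ground state satisfies
\begin{equation}\label{magn}
\lim_{N\to\infty}\langle\sigma_1\rangle=\nabla_h\big(e(\alpha_1)+e(\alpha_2)\big).
\end{equation}
If $(-1)^{N+1}h_z\tilde h_z\le0$, the ground state energy is $Ne_\infty+e_b+\min\{m,\varepsilon_r:r\in\mathcal B\}+o(1)$.
\end{corollary}

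{\it Proof}: Only (\ref{magn}) needs an argument. The ground state energy is concave in $h$, with gradient $\langle\sigma_1\rangle$. The sum $e(\alpha_1)+e(\alpha_2)$ is smooth for $h_z\ne0$, since it is analytic and symmetric in $p(\alpha_1),p(\alpha_2)$. When concave functions converge to a differentiable function, their gradients converge.\finproof

\begin{remark}
For $h=(0,0,h_z)$ and $h_z\downarrow0$, formula (\ref{magn}) and Jacobi's four-square identity give
\[
\langle\sigma^z_1\rangle\longrightarrow-\prod_{k\ge1}\Big(\frac{1-q^{2k}}{1+q^{2k}}\Big)^4.
\]
This is the spontaneous boundary magnetization obtained with vertex operators in \cite{JKKKM}.
\end{remark}

\section{Extension to the closed XYZ chain}
Let $H_{\rm XYZ}$ be given by (\ref{Hcl}) with couplings $0<J_x<J_y<J_z$ in place of $1,1,\Delta$, normalized by $J_x+J_y=2$. There are unique $k\in(0,1)$ and $y>0$ with
\[
J_x=1-ky,\qquad J_y=1+ky,\qquad J_z^2=(1+y)(1+k^2y).
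\]
Let $\theta_j$ be the Jacobi theta functions of modulus $k$, and write their nome as $e^{-2\eta'}$. As $ky<1$, there is a unique $\gamma=i\eta$ with $0<\eta<\eta'/2$ and $\theta_1(\gamma)/\theta_4(\gamma)=i\sqrt{ky}$. Put $J=\sqrt y/\theta_3(0)^2$.

\begin{theorem}\label{thxyz}
Theorem \ref{thcl} holds for $H_{\rm XYZ}$, with $\varepsilon$ multiplied by $J/\sinh\eta$ and with $e_\infty$ given by (\ref{exyz}) below. In particular, two eigenvalues are exponentially close to $Ne_\infty$, and all the others lie above them by at least $2mJ/\sinh\eta-o(1)$.
\end{theorem}

{\it Proof}: Baxter's eight-vertex matrix \cite{Bax} is obtained from $R$ by replacing $\sin(x+\gamma)$, $\sin x$, $\sin\gamma$ and the two corner zeros with $\omega_j/\theta_4(0)$, $j=1,\dots,4$, respectively, where
\begin{align*}
\omega_1&=\theta_4(\gamma)\theta_4(x)\theta_1(x+\gamma),&\omega_2&=\theta_4(\gamma)\theta_1(x)\theta_4(x+\gamma),\\
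\omega_3&=\theta_1(\gamma)\theta_4(x)\theta_4(x+\gamma),&\omega_4&=\theta_1(\gamma)\theta_1(x)\theta_1(x+\gamma).
\end{align*}
It satisfies the Yang--Baxter equation and (\ref{Rprop}), with $\sin$ replaced by $\vartheta=\theta_1\theta_4$. Its homogeneous transfer matrices commute, and $H_{\rm XYZ}=2iJ\big(\log(t/\omega_3^N)\big)'(0)-NJ_z$.

The matrix $G$ still kills the antisymmetric vector. Its eigenvalues on $W$ are the values of $-i(\omega_1\pm\omega_4)/\theta_4(0)$ and $-2i\omega_2/\theta_4(0)$ at $x=\gamma$. They are positive, because $2\eta<\eta'$ and $|\omega_4/\omega_1|=ky<1$ at that point.

The zeros of $\vartheta$ form the lattice $\pi\mathbb Z+i\eta'\mathbb Z$. So $\vartheta(x+\gamma)\vartheta(x-\gamma)$ is positive on $\R$ and has no zero in $S_2$. Dividing the coefficient of $e^{2ilx}$ in its logarithm by $2\cosh l\eta$ defines $\log\kappa$ for $|\im x|<3\eta/2$, with $\kappa^+\kappa^-=\vartheta(x+\gamma)\vartheta(x-\gamma)$. Set
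\begin{equation}\label{exyz}
e_\infty=2iJ\big(\log(\kappa^+/\omega_3)\big)'(0)-J_z.
\end{equation}
These are all the properties used in Lemma \ref{schwarz}. Hence $F=t^-/\kappa^N$ satisfies $\|F^+F^--1\|\le3|\tau|^N$, and parts {\it 1} and {\it 2} follow as before. This bound does not depend on $k$. The spectrum of $\mathcal N$ is therefore unchanged when $k\to0$ at fixed $\eta$. In that limit $F$ becomes $F_{\rm cl}$, which gives part {\it 3}.\finproof

For the XYZ chain we do not prove the matching upper bound on the gap, which is predicted in \cite{JKM}.

\vspace{6mm}
\centerline{\bf\large Appendix A: The functions $\phi_c$, $\tau$ and $\varepsilon$}
\vspace{3mm}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

Let $\mathsf g(t)=\prod_{k\ge0}(1-q^{4k+1}t)/(1-q^{4k+3}t)$. Then
\[
\mathsf g(qt)\,\mathsf g(t/q)=1-t,\qquad \log\mathsf g(t)=-\sum_{k\ge1}\frac{t^k}{2k\cosh k\eta}\quad(|t|<1/q).
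\]

\noindent$\bullet$ {\bf The function $\phi_c$.} For $c\ne1$, put $\phi_c(x)=\mathsf g(ce^{2ix})\,\mathsf g(ce^{-2ix})/(1-c)$. It is even and $\pi$-periodic, and
\begin{equation}\label{A1}
\phi_c(\gamma/2)=1,\qquad\phi_c^+\phi_c^-=1+p(c)\sin^2x,\qquad p(c)=\frac{4c}{(1-c)^2}=p(1/c).
\end{equation}
For $|c|\le1/q$ it is holomorphic on $S_2$, and its zeros there are the solutions of $e^{\pm2ix}=qc$.\vspace{2mm}

\noindent$\bullet$ {\bf The function $\tau$.} Put
\begin{equation}\label{A2}
\tau(x)=iq^{1/2}e^{-ix}\frac{\mathsf g(e^{2ix}/q)}{\mathsf g(qe^{-2ix})}=2q^{1/2}\sin x\prod_{k\ge1}\frac{1-2q^{4k}\cos2x+q^{8k}}{1-2q^{4k-2}\cos2x+q^{8k-4}}.
\end{equation}
It is odd and real on $\R$, and satisfies $\tau(x+\pi)=-\tau(x)$ and $\tau^+\tau^-=1$. Its zeros and poles are simple, at the even and odd multiples of $\gamma$ respectively. Hence $|\tau|=1$ on the edges of $S$, and $|\tau|<1$ inside.\vspace{2mm}

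\noindent$\bullet$ {\bf Energies.} For $|c|<q^{-2}$, $c\neq1$, put
\[
e(c)=-2\sinh\eta\,\Big(\frac c{1-c}-2\sum_{k\ge1}\frac{c^kq^{2k}}{1+q^{2k}}\Big).
\]
For $|c|<1$ this equals $-2\sinh\eta\sum_{k\ge1}c^k\tanh k\eta$. Differentiating the series for $\log\mathsf g$ gives
\begin{equation}\label{A3}
\sin\gamma\,(\log\phi_c)'(\gamma/2)=e(c),\qquad2\sin\gamma\,(\log\tau)'(\gamma/2-z)=\varepsilon(z).
\end{equation}
The series (\ref{eps}) is a multiple of the Fourier series of Jacobi's function dn. Its product expansion, which also continues it beyond $S$, is
\begin{equation}\label{A5}
\varepsilon(z)=2\sinh\eta\prod_{k\ge1}\Big(\frac{1-q^{2k}}{1+q^{2k}}\Big)^2\,\frac{(1+q^{2k-1}e^{2iz})(1+q^{2k-1}e^{-2iz})}{(1-q^{2k-1}e^{2iz})(1-q^{2k-1}e^{-2iz})}.
\end{equation}

\noindent$\bullet$ {\bf Inversion of the parameter.} One has
\begin{equation}\label{A4}
\phi_{1/c}(x)=\phi_c(x)\,\tau(z-x)\,\tau(z+x)\qquad\hbox{for}\quad e^{2iz}=q/c.
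\end{equation}
Indeed, for $q<|c|<1$ both sides are holomorphic on $\overline S$ and have the same zeros there. They satisfy the same relation (\ref{A1}) and equal $1$ at $\gamma/2$. So they agree by Lemma \ref{fourier}, and the general case follows by analytic continuation.

\end{document}
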